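\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,total={6in,8.6in}]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Spheres in graphs of polynomial growth]{Spheres in transitive graphs of polynomial growth: the volume exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

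\begin{document}

\begin{abstract}
We show that in a transitive graph whose balls grow like $r^d$, every sphere of radius $r$ has $r^{d-1+o(1)}$ vertices. The error factor is at most $\exp(C(\log\log r)^{\nu})$. For Cayley graphs of nilpotent groups of step $s\geq 3$, the best previous upper bound was of order $r^{d-1/s}$. Our estimate is local, and it applies to the level sets of the distance to an arbitrary set of vertices. As an application we find the cost of isolating a ball in long-range percolation, and we obtain a lower bound on the tail of finite clusters that needs no hypothesis on spheres.
\end{abstract}

\maketitle

{\footnotesize\hspace{1em}MSC2020 Class: 20F65, 20F18, 82B43.}

\section{Introduction}
Throughout, $G$ is an infinite, connected, locally finite transitive graph of polynomial growth, with vertex set $V$, graph metric $d_G$ and a distinguished vertex $o$. The ball of radius $r$ around $x$ is $B(x,r)$, and the ball and the \textbf{sphere} of radius $r$ around $o$ are $B(r)$ and $S(r)$. By the work of Gromov, Trofimov, Bass and Guivarc'h \cite{Gro81,Tro85,Bas72,Gui73}, there is an integer $d\geq1$ such that
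\begin{equation}\label{eq:growth}
    c\,r^d\leq \#B(r)\leq C\,r^d \qquad (r\geq 1).
\end{equation}
On average, then, a sphere has order $r^{d-1}$ vertices. It is well known that no sphere is much smaller.

\begin{lemma}\label{lem:lower}
There exists $c=c(G)>0$ such that $\#S(r)\geq c\,r^{d-1}$ for all $r\geq1$.
\end{lemma}

\begin{proof}
Every finite set $W\subset V$ has at least $c(\#W)^{(d-1)/d}$ vertices with a neighbour outside $W$, see \cite{CSC93} and \cite[Lemma 10.46]{LP16}. When $W=B(r)$ these vertices lie in $S(r)$.
\end{proof}

The difficulty is to rule out exceptional spheres that are much larger than average. The bound $\#S(r)\leq Cr^{d-1}$ is the weak form of a conjecture of Breuillard and Le Donne \cite[Conjecture 10]{BLD13}. It is also the hypothesis under which Moreno Alonso and Komj\'athy \cite{MK26a} obtain matching bounds for the tail of finite clusters in long-range percolation. Beyond nilpotency step two, the known upper bounds all have an exponent strictly larger than $d-1$, and this exponent tends to the trivial value $d$ as the step grows. In this paper we prove that the exponent is always $d-1$.

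\subsection{Main results}
All our error terms have the form
\begin{equation}\label{eq:psi}
    \Psi(t)=\exp\left(C(\log\log 16t)^{\nu}\right)\qquad (t\geq1).
\end{equation}
A statement involving $\Psi$ means that it holds for some finite constants $C,\nu\geq 1$. Note that $\Psi(t)=t^{o(1)}$, and that constant factors and powers of $\log t$ can be absorbed into $\Psi$.

\begin{theorem}[Volume of spheres]\label{thm:sphere}
Let $G$ be a transitive graph of polynomial growth with $d\geq1$. Then for all $r\geq 1$
\begin{equation}
    \#S(r)\leq r^{d-1}\,\Psi(r),
\end{equation}
where $\Psi$ depends only on $G$. In particular, $\log \#S(r)/\log r\to d-1$ as $r\to\infty$.
\end{theorem}

This covers every Cayley graph of every group of polynomial growth. We do not prove the bound with a constant in place of $\Psi(r)$, see Section \ref{subsubsec:remaining}. Theorem \ref{thm:sphere} is a special case of a local estimate, in which the centre of the sphere is replaced by any set and the loss depends only on a ratio of scales.

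\begin{theorem}[Volume of level sets]\label{thm:level}
Let $G$ be a transitive graph of polynomial growth with $d\geq1$. For every non-empty $A\subset V$, every $y\in V$ and all integers $1\leq a\leq R\leq 2n$,
\begin{equation}
    \#\{x\in B(y,R): n\leq d_G(x,A)\leq n+a\}\leq a\,R^{d-1}\,\Psi(R/a),
\end{equation}
where $\Psi$ depends only on $G$.
\end{theorem}

For Cayley graphs of nilpotent groups the estimate is uniform: Theorem \ref{thm:group} below gives $\#S(r)\leq \Psi(r)\#B(r)/r$ with constants that depend only on the step and the number of generators.

Write $B(A,n)$ for the $n$-neighbourhood of $A$. The next result says that all such neighbourhoods have annular decay with every exponent less than one.

\begin{corollary}\label{cor:annular}
Let $G$ be a transitive graph of polynomial growth. For every finite non-empty $A\subset V$ and all integers $1\leq a\leq n$,
\begin{equation}
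    \#B(A,n+a)\leq\Big(1+\frac an\,\Psi(n/a)\Big)\,\#B(A,n).
\end{equation}
\end{corollary}

We turn to percolation. Let $J:V\times V\to[0,\infty)$ be a symmetric kernel, invariant under the automorphisms of $G$, such that for some $\alpha>1$ and $R_J\geq1$
\begin{equation}\label{eq:kernel}
    c_J\,d_G(x,y)^{-d\alpha}\leq J(x,y)\leq C_J\,d_G(x,y)^{-d\alpha}\quad\text{whenever } d_G(x,y)\geq R_J.
\end{equation}
In \textbf{long-range percolation} each pair $\{x,y\}$ is open independently with probability $1-\exp(-\beta J(x,y))$. We denote the law by $\P_\beta$, the cluster of $o$ by $K$, and the threshold for $\P_\beta(\#K=\infty)>0$ by $\beta_c$. A finite set $W$ has no open edge to its complement with probability $\exp(-\beta J(W,W^c))$, where $J(W,W^c)=\sum_{x\in W,y\notin W}J(x,y)$.

\begin{corollary}[Isolation of balls]\label{cor:isolation}
Let $G$ be a transitive graph of polynomial growth, let $J$ satisfy \eqref{eq:kernel}, and let $r\geq R_J$. Then, with constants depending only on $G$ and $J$,
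\begin{align*}
    c\,r^{d(2-\alpha)}&\leq J(B(r),B(r)^c)\leq C\,r^{d(2-\alpha)} &&\text{if }1<\alpha<1+1/d,\\
    c\,r^{d-1}&\leq J(B(r),B(r)^c)\leq r^{d-1}\,\Psi(r) &&\text{if }\alpha\geq 1+1/d.
\end{align*}
\end{corollary}

\begin{corollary}[Cluster-size decay]\label{cor:cluster}
In the same setting, let $d\geq2$, let $\beta>\beta_c$ and put $\zeta=\max(2-\alpha,(d-1)/d)$. Then for all $n\geq1$
\begin{equation}
    \P_\beta(n\leq\#K<\infty)\geq\exp\left(-n^{\zeta}\,\Psi(n)\right),
\end{equation}
where $\Psi$ depends only on $G$, $J$ and $\beta$.
\end{corollary}

\subsection{Discussion}
\subsubsection{Related results}
Colding and Minicozzi \cite{CM98} and Tessera \cite{Tes07} proved that $\#S(r)\leq Cr^{d-\delta}$ for some $\delta>0$ determined by the doubling constant. Their argument works in any doubling geodesic space.

Sharper bounds came from the error term in Pansu's asymptotic formula $\#B(r)\sim c\,r^d$ \cite{Pan83}. For nilpotent groups of step two, Stoll \cite{Sto98} showed that the error is $O(r^{d-1})$, which gives $\delta=1$. For step $s\geq3$, Breuillard and Le Donne \cite{BLD13} obtained $\delta=2/(3s)$. The best known value is $\delta=1/s$, from the work of Gianella \cite{Gia17} and Bodart \cite{Bod25}; it holds for Cayley graphs of virtually nilpotent groups. We refer to \cite[Section 1.2.4]{MK26a} for a recent account.

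Our proof does not compare $G$ with its asymptotic cone, and it gives no information about the error term in Pansu's formula.

\subsubsection{Finite clusters in long-range percolation}
The bound $\P_\beta(n<\#K<\infty)\leq\exp(-cn^\zeta)$ is known for $d\geq2$ in two regimes: for $\alpha>1+1/d$ and $\beta$ large \cite[Theorem 1.3]{MK26a}, and for $\alpha\leq1+1/d$ and all $\beta>\beta_c$ (see \cite[Theorem 1.9]{MK26a} and \cite{MK26b}). The lower bound in \cite[Theorem 1.4]{MK26a} requires $\beta$ to be large. It assumes $\#S(r)\leq Cr^{d-\delta}$ and has exponent $\zeta+(1-\delta)/d$. By Theorem \ref{thm:sphere} this assumption holds for every $\delta<1$. Corollary \ref{cor:cluster} also removes the condition on $\beta$ from the lower bound, and in both regimes it gives
\[
    \P_\beta(n\leq\#K<\infty)=\exp\big(-n^{\zeta+o(1)}\big).
\]
For this last application one is free to choose the radius, so an average over radii could replace Theorem \ref{thm:level}. No such shortcut is available for Corollary \ref{cor:isolation}, which concerns every radius.

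\subsubsection{The remaining factor}\label{subsubsec:remaining}
We split the scales between $1$ and $r$ into a number of ranges that is polynomial in $\log\log r$, and we pay separately for each range. Removing $\Psi$ by this method would require a bound, independent of $r$, on the number of scales at which a geodesic can turn as it approaches its endpoint. This resembles the regularity problem for sub-Riemannian geodesics, and we leave it open.

\subsection{About the proofs}
\subsubsection{Outline of the proof}
By Trofimov's theorem we may work in a nilpotent group. Let $u$ be the distance to $A$, and let $g$ lie on a level set of $u$. Suppose that a short word $b$ makes $u(gb^m)$ decrease linearly for all $m$ in some range. The lines $gb^m$ issuing from well-separated points of the level set then have disjoint thickenings, so over that range of scales the level set has codimension one. Our task is to find such a $b$ at nearly all scales.

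We lift a geodesic from $g$ to $A$ to a word in a free nilpotent group, and take $b$ to be the average direction of an initial segment. To travel from $gb^m$ to $A$ we follow the same word with some pieces deleted. The resulting path is shorter, but it misses its target by a product of commutators. We remove this error one step of the lower central series at a time, by inserting short words at larger and larger scales.

The correction succeeds when the word stays very close to some subspace and also spreads out inside that subspace at several well-separated scales. A word need not behave like this at a given scale. However, its widths are monotone functions of the scale, and this alone forces the required behaviour outside a small set of scales. No regularity of geodesics is assumed.

\subsubsection{Origin of the tools}
The layer-by-layer correction of endpoints is due to Hakavuori and Le Donne \cite{HLD16}, building on Leonardi and Monti \cite{LM08}. It was used in \cite{MPV18,HLD23} to find straight tangents to geodesics in Carnot groups. Comparing a geodesic with its average direction by cutting it into pieces goes back to Burago \cite{Bur92}. That a cone condition bounds the size of a hypersurface is classical, see \cite{FS16} for Carnot groups.

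The new points are the use of these corrections to produce one direction of descent over a whole range of scales (Proposition \ref{prop:descent}), and the decomposition of scales (Proposition \ref{prop:scales}) that makes them applicable to an arbitrary word.

\subsection{Organisation}
Section \ref{sec:prelim} reduces the problem to nilpotent groups and contains two perturbation estimates. The decomposition of scales is in Section \ref{sec:scales}, and the direction of descent is constructed in Section \ref{sec:descent}. Theorems \ref{thm:sphere} and \ref{thm:level} and Corollary \ref{cor:annular} are proved in Section \ref{sec:counting}, and the results on percolation in Section \ref{sec:percolation}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Let $\Gamma$ be a nilpotent group of step at most $s$, where $s\geq2$, and let $\Sigma=\{\sigma_1,\dots,\sigma_k\}$ be a symmetric generating set. We write $|g|_\Sigma$ for word length and $\Lambda(r)=\{g:|g|_\Sigma\leq r\}$. Translates of $\Lambda(r)$ are always left translates.

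For an integer $\kappa\geq1$, a left-invariant metric $\varrho$ on $\Gamma$ is \textbf{$\kappa$-roughly geodesic} if $\varrho(1,\sigma)\leq\kappa$ for all $\sigma\in\Sigma$, and every $g\in\Gamma$ is a product $g_1\cdots g_\ell$ of elements of $\Sigma$ with
\begin{equation}\label{eq:rough}
    \ell\leq\varrho(1,g)+\kappa
    \quad\text{and}\quad
    \varrho(1,g_{i+1}\cdots g_j)\leq j-i+\kappa\quad(0\leq i\leq j\leq\ell).
\end{equation}
Such a metric has finite balls. The word metric is $1$-roughly geodesic.

From Section \ref{subsec:free} to the end of the proof of Theorem \ref{thm:group}, the letter $C$ denotes a constant that depends only on $k$, $s$ and $\kappa$ and may change from line to line. Any further dependence is shown by a subscript.

\subsection{Reduction to nilpotent groups}
\begin{lemma}\label{lem:reduction}
Let $G$ be a transitive graph of polynomial growth. There are a nilpotent group $\Gamma$, a finite symmetric generating set $\Sigma$ with $\#\Lambda(r)=O(r^d)$, a $\kappa$-roughly geodesic metric $\varrho$, and a map $\varphi:V\to\Gamma$ with fibres of bounded size, such that for all $x,y\in V$
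\[
    |\varrho(\varphi(x),\varphi(y))-d_G(x,y)|\leq\kappa
    \quad\text{and}\quad
    |\varphi(x)^{-1}\varphi(y)|_\Sigma\leq d_G(x,y).
\]
\end{lemma}

\begin{proof}
Trofimov's theorem \cite{Tro85} provides an $\mathrm{Aut}(G)$-invariant partition of $V$ into finite blocks, such that the group induced by $\mathrm{Aut}(G)$ on the blocks is finitely generated, virtually nilpotent and has finite stabilisers. Let $\Gamma$ be a torsion-free nilpotent subgroup of finite index in this group. It acts freely on the blocks, with finitely many orbits.

Let $O$ be the block of $o$, and let $\varrho(g,g')$ be the Hausdorff distance in $G$ between $gO$ and $g'O$. This is a left-invariant metric. For $x\in V$ choose $\varphi(x)$ so that $\varphi(x)O$ is nearest to $x$. All blocks have the same diameter and $d_G(x,\varphi(x)O)$ is bounded, so $|\varrho(\varphi(x),\varphi(y))-d_G(x,y)|$ is at most some integer $C_0$. Hence $\varphi$ has fibres of bounded size, and it is onto because $\varphi=g$ on $gO$.

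Put $\kappa=C_0+1$ and $\Sigma=\{g:\varrho(1,g)\leq\kappa\}$. The map $\varphi$ sends paths in $G$ to paths with steps in $\Sigma$, and the image of a geodesic from $O$ to $gO$ satisfies \eqref{eq:rough}. Finally, $\Lambda(r)\subset\varphi(B(\kappa r+C_0))$.
\end{proof}

We will deduce all our results from the following statement.

\begin{theorem}\label{thm:group}
Let $\varrho$ be a $\kappa$-roughly geodesic metric on $\Gamma$, let $A\subset\Gamma$ be non-empty, and put $u(g)=\varrho(g,A)$. For every $\gamma\in\Gamma$ and all integers $1\leq a\leq R\leq4n$,
\begin{equation}
    \#\{g\in\gamma\Lambda(R):n\leq u(g)\leq n+a\}\leq\frac aR\,\Psi(R/a)\,\#\Lambda(R),
\end{equation}
where $\Psi$ is given by \eqref{eq:psi} with $\nu=k(s-1)+2$ and $C=C(k,s,\kappa)$.
\end{theorem}

\subsection{The free nilpotent group}\label{subsec:free}
Let $\TT=\bigoplus_{j=0}^s(\R^k)^{\otimes j}$ be the truncated tensor algebra. We write $x_j$ for the component of degree $j$ of $x\in\TT$, and $|x_j|$ for its Euclidean norm. Let $\ff$ be the Lie subalgebra generated by $\R^k$, and let $F=\exp\ff$. The map $\pi(x)=x_1$ is a homomorphism from $F$ to $\R^k$. Inversion in $F$ is the restriction of the linear map that reverses tensors and multiplies degree $j$ by $(-1)^j$. It follows from this and the binomial theorem that
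\[
    \norm{x}=\max_{1\leq j\leq s}\left(j!\,|x_j|\right)^{1/j}
\]
satisfies $\norm{x^{-1}}=\norm x$ and $\norm{xy}\leq\norm x+\norm y$ on $F$. Also $\norm{\exp v}=|v|$ for $v\in\R^k$.

Let $F_\Z$ be the subgroup generated by $\exp e_1,\dots,\exp e_k$, where $e_1,\dots,e_k$ is the standard basis. We use the following standard facts, see \cite[Chapter II]{Rag72}, \cite[Chapter 7]{FV10} and \cite{Gui73}.
\begin{enumerate}
\item[(F1)] The group $F_\Z$ is free nilpotent of step $s$ on these generators. Hence there is a homomorphism $\Pi:F_\Z\to\Gamma$ with $\Pi(\exp e_i)=\sigma_i$.
\item[(F2)] It is a cocompact lattice in $F$. Hence for every $x\in F$ we can fix $\hat x\in F_\Z$ with $\norm{x^{-1}\hat x}\leq C$.
\item[(F3)] The word length of $x\in F_\Z$ is at most $C(\norm x+1)$. Hence $\varrho(1,\Pi x)\leq C(\norm x+1)$.
\item[(F4)] A word ball of radius $2r$ in $F_\Z$ is covered by $C$ word balls of radius $r$, for all $r\geq1$. Applying $\Pi$, the set $\Lambda(2r)$ is covered by $C$ translates of $\Lambda(r)$.
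\end{enumerate}

A \textbf{word} of length $\ell$ is a sequence $\xi_1,\dots,\xi_\ell$ in $\{e_1,\dots,e_k\}$. We identify it with the family of its subwords
\[
    w(i,j)=\exp(\xi_{i+1})\cdots\exp(\xi_j)\in F_\Z\qquad(0\leq i\leq j\leq\ell),
\]
and we put $w(j)=w(0,j)$. Since $\Sigma$ is symmetric, every product of elements of $\Sigma$ is the image of a word under $\Pi$. The coordinates of $\pi w(i,j)$ are non-negative and sum to $j-i$, so
\begin{equation}\label{eq:word}
    (j-i)/\sqrt k\leq|\pi w(i,j)|\leq\norm{w(i,j)}\leq j-i.
\end{equation}

\subsection{Perturbation estimates}
For $T\geq1$ we measure errors at scale $T$ with the norm
\[
    |x|_T=\sum_{j=0}^sT^{-j}|x_j|\qquad(x\in\TT).
\]
It is submultiplicative. For $x,y\in F$ we have $|x^{-1}-y^{-1}|_T=|x-y|_T$ and $|x-1|_T\leq e^{\norm x/T}-1$. In particular, (F2) gives
\begin{equation}\label{eq:rounding}
    |\hat x-x|_T\leq C/T\quad\text{whenever }\norm x\leq T.
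\end{equation}

\begin{lemma}[Stability of products]\label{lem:stability}
Let $x^{(1)},\dots,x^{(m)},y^{(1)},\dots,y^{(m)}\in F$ all have $\norm\cdot\leq MT$, and suppose that $|x^{(i)}-y^{(i)}|_T\leq\epsilon$ for each $i$. Then
\[
    \norm{(x^{(1)}\cdots x^{(m)})^{-1}\,y^{(1)}\cdots y^{(m)}}\leq C_{m,M}\,\epsilon^{1/s}\,T.
\]
\end{lemma}

\begin{proof}
Let $z$ be the element on the left. If $\epsilon>1$, use $\norm z\leq2mMT$. Otherwise, note that every factor and its inverse have $|\cdot|_T\leq e^M$. Exchanging the factors one at a time gives $|z-1|_T\leq C_{m,M}\epsilon$. Thus $|z_j|\leq C_{m,M}\epsilon T^j$ for $1\leq j\leq s$.
\end{proof}

For a subspace $U\subset\R^k$, the orthogonal projection onto $U$ extends to an algebra endomorphism $P_U$ of $\TT$. It maps $F$ to $F$ and does not increase $\norm\cdot$.

\begin{lemma}[Flat words]\label{lem:flat}
Let $w$ be a word of length at least $T$, and suppose that $\dist(\pi w(i),U)\leq\delta$ for all $i\leq T$. Then
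\[
    |w(i,j)-P_Uw(i,j)|_T\leq C\delta/T\qquad(0\leq i\leq j\leq T).
\]
\end{lemma}

\begin{proof}
Let $X:[i,j]\to\R^k$ interpolate $t\mapsto\pi w(i,t)$ linearly, and put $Y=P_UX$ and $Z=X-Y$. Then $|Z|\leq2\delta$ and $Z(i)=0$. Let $f$ and $h$ solve $df=f\,dX$ and $dh=h\,dY$ with $f(i)=h(i)=1$, so that $f(j)=w(i,j)$ and $h(j)=P_Uw(i,j)$. Since $d(h^{-1})=-dY\,h^{-1}$, we have $d(fh^{-1})=f\,dZ\,h^{-1}$. Integration by parts gives
\[
    f(j)h(j)^{-1}-1=f(j)Z(j)h(j)^{-1}-\int_i^jf\,dX\,Z\,h^{-1}+\int_i^jf\,Z\,dY\,h^{-1}.
\]
In the norm $|\cdot|_T$, the paths $f$ and $h^{\pm1}$ are bounded by $e$, the paths $X$ and $Y$ have length at most $1$, and $Z$ is bounded by $2\delta/T$. Each term on the right is therefore at most $2e^2\delta/T$. Multiply by $h(j)$.
\end{proof}

\section{Decomposition of scales}\label{sec:scales}
Here we define the ranges of scales on which a word can be corrected, and we show that few of them cover almost all scales. The word is arbitrary and need not be geodesic.

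Fix a word $w$ of length $\ell$. For $1\leq p\leq k+1$ and $T\leq\ell$, its \textbf{$p$-th width} at time $T$ is
\[
    \omega_p(T)=\min_{\dim U=p-1}\ \max_{i\leq T}\ \dist(\pi w(i),U),
\]
the minimum being over subspaces of $\R^k$. It is non-decreasing in $T$ and at most $T$, and $\omega_{k+1}=0$. For integers $0\leq y\leq\log_2\ell$ put
\[
    \lambda_p(y)=\log_2\max\left(1,\omega_p(2^y)\right).
\]

Fix an integer $Q\geq s+k$. All intervals in this section have integer endpoints and positive length. For $0\leq p\leq k$ and $1\leq m\leq s$, the interval $[x,x']$ has \textbf{type $(p,m)$} if there are integers $x'=y_1\leq y_2\leq\dots\leq y_m\leq\log_2\ell$ such that
\begin{align}
    \lambda_{p+1}(y_m)&\leq x-Q(y_m-x),\label{eq:G1}\\
    \lambda_p(y_{j})&\geq x+Q(y_{j-1}-x)\qquad(2\leq j\leq m).\label{eq:G2}
\end{align}
For $p=0$ we only use $m=1$. Condition \eqref{eq:G1} says that the word stays very close to a subspace of dimension $p$ up to time $2^{y_m}$. Condition \eqref{eq:G2} says that at each time $2^{y_j}$ it has spread out in all $p$ directions, far beyond the previous scale. An interval is \textbf{$Q$-good} if it has type $(p,s)$ for some $p\geq1$.

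\begin{proposition}\label{prop:scales}
Every interval of length $N$ contained in $[0,\log_2\ell]$ can be cut into at most
\[
    \left(C_Q\log(N+1)\right)^{k(s-1)+1}
\]
intervals, each of which is $Q$-good or has length one.
\end{proposition}

The proof consists of repeated Whitney decompositions. Say that $[x,x']$ is \textbf{far above} $z\in\R$ if $z\leq x-Q(x'-x)$, and \textbf{far below} $z$ if $z\geq x+Q(x'-x)$.

\begin{lemma}\label{lem:whitney}
For every $z\in\R$, an interval $I$ of length $N$ can be cut into at most $C_Q\log(N+1)$ intervals, each of which has length one, is far above $z$, or is far below $z$.
\end{lemma}

\begin{proof}
It suffices to prove the claim with $z$ replaced by the nearest point of $I$. Start at the left end of $I$ and move from $x$ to $x+\max(1,\lfloor|x-z|/Q\rfloor)$, stopping at the right end. Each piece has one of the three properties.

At most $2Q+1$ steps start within distance $Q$ of $z$. Every other step, except possibly the last, multiplies the distance to $z$ by at most $1-1/(2Q)$ if $x<z$, and by at least $1+1/(2Q)$ if $x>z$. These steps start at distances in $[Q,N]$ from $z$, which gives the count.
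\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scales}]
First apply Lemma \ref{lem:whitney} with $z=0$. No piece is far below $0$. As $\lambda_{k+1}=0$, the pieces far above $0$ have type $(k,1)$.

Now let $[x,x']$ have type $(p,m)$ with $p\geq1$ and $m<s$, witnessed by $y_1,\dots,y_m$. Apply Lemma \ref{lem:whitney} to $[x,x']$ with $z=\lambda_p(x')$, and let $[a,a']$ be one of the pieces.

If $[a,a']$ is far above $z$, then by monotonicity
\[
    \lambda_p(a')\leq z\leq a-Q(a'-a),
\]
so it has type $(p-1,1)$.

If $[a,a']$ is far below $z$, then it has type $(p,m+1)$, witnessed by $a',y_1,\dots,y_m$. Indeed, the one new condition is $\lambda_p(y_1)=z\geq a+Q(a'-a)$. The old conditions remain true when $x$ is replaced by $a\geq x$, because the right side of \eqref{eq:G1} increases with $x$ and the right side of \eqref{eq:G2} decreases with $x$.

No interval has type $(0,1)$, since \eqref{eq:word} gives $\lambda_1(x')\geq x'-\frac12\log_2k>x-Q$. We continue subdividing until every piece is $Q$-good or has length one. Each subdivision either lowers $p$, or keeps $p$ and raises $m$. Along any chain of pieces there are thus at most $s-1$ subdivisions for each of the $k$ values of $p$, in addition to the first one.
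\end{proof}

\section{A direction of descent}\label{sec:descent}
Let $A$ and $u$ be as in Theorem \ref{thm:group}. For each $g\in\Gamma$ choose a nearest point of $A$. By \eqref{eq:rough} we can fix a word $w=w_g$, of some length $\ell$, such that
\begin{equation}\label{eq:geodesic}
    g\,\Pi w(\ell)\in A,\qquad |\ell-u(g)|\leq\kappa,\qquad \varrho(1,\Pi w(i,j))\leq j-i+\kappa
\end{equation}
for all $0\leq i\leq j\leq\ell$. The aim of this section is the following proposition.

\begin{proposition}[Descent]\label{prop:descent}
There are integers $L$ and $Q$, depending only on $k$, $s$ and $\kappa$, with the following property. If $[x,x']$ is $Q$-good for $w_g$, then there exists $b\in\Lambda(L)$ such that
\begin{equation}\label{eq:descent}
    u(gb^m)\leq u(g)-Lm/2
\end{equation}
for every integer $m$ with $2^x\leq Lm\leq2^{x'}$.
\end{proposition}

We choose $L$ and $Q$ at the end of the section. Until then, constants written $C$ do not depend on them.

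Fix $g$ and an interval $[x,x']$ of type $(p,s)$ for $w=w_g$. Put $T_0=2^x$, $T_j=2^{y_j}$, $T=T_s$ and $\delta=2^{\lambda_{p+1}(y_s)}$. Then $T_1\geq2T_0$, and \eqref{eq:G1} and \eqref{eq:G2} read
\begin{equation}\label{eq:good}
    1\leq\delta\leq T_0\left(\frac{T_0}{T}\right)^Q,
    \qquad
    \omega_p(T_j)\geq T_0\left(\frac{T_{j-1}}{T_0}\right)^Q\quad(2\leq j\leq s).
\end{equation}
In particular,
\begin{equation}\label{eq:margins}
    \delta\leq2^{-Q}T_0,\qquad T_0\geq2^Q,\qquad T_j\geq\omega_p(T_j)\geq2(T_{j-1}+\delta)\quad(2\leq j\leq s).
\end{equation}

Choose a subspace $U$ of dimension $p$ with $\dist(\pi w(i),U)\leq\delta$ for all $i\leq T$, and put $h(i,j)=P_Uw(i,j)$ and $h(j)=h(0,j)$. Let $\ff_j(U)$ be the part of degree $j$ of the Lie algebra generated by $U$, and let
\[
    H_j=\exp\bigoplus_{i\geq j}\ff_i(U),\qquad H=H_1.
\]
Then $h(i,j)\in H$. The subgroup $H_j$ is central in $H$ modulo $H_{j+1}$, and $H_{s+1}$ is trivial. We first work with the projected word $h$, and return to the lattice afterwards.

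\subsection{Correcting commutator errors}
\begin{lemma}[Spanning increments]\label{lem:span}
For $2\leq j\leq s$ there are times $T_{j-1}=i_0<i_1<\dots<i_p\leq T_j$ such that every unit vector of $U$ is a linear combination of the vectors $q_l=\pi h(i_{l-1},i_l)$, $1\leq l\leq p$, with coefficients at most $2p/\omega_p(T_j)$ in absolute value.
\end{lemma}

\begin{proof}
Put $\omega=\omega_p(T_j)$ and $v_i=\pi h(T_{j-1},i)$ for $T_{j-1}\leq i\leq T_j$. Let $\theta\in U$ be a unit vector. The subspace $U\cap\theta^\perp$ has dimension $p-1$, so for some $i\leq T_j$ the point $\pi w(i)$ is at distance at least $\omega$ from it. Hence $|\langle\theta,\pi w(i)\rangle|\geq\omega-\delta$. By \eqref{eq:word} and \eqref{eq:margins} it follows that $i>T_{j-1}$ and
\[
    |\langle\theta,v_i\rangle|\geq\omega-\delta-T_{j-1}\geq\omega/2.
\]
As $\theta$ was arbitrary, the convex hull of the vectors $\pm v_i$ contains the ball of radius $\omega/2$ in $U$.

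Choose $i_1<\dots<i_p$ to maximise the volume spanned by $v_{i_1},\dots,v_{i_p}$. By Cramer's rule, every $v_i$ is a combination of these with coefficients in $[-1,1]$. So every unit vector of $U$ is a combination of them with coefficients at most $2/\omega$ in absolute value. To finish, substitute $v_{i_l}=q_1+\dots+q_l$.
\end{proof}

\begin{lemma}[Correction]\label{lem:correction}
Suppose that $Q$ is sufficiently large in terms of $k$ and $s$. For every $E\in H_2$ with $\norm E\leq3T_1$ there is a product $X$ such that
\[
    E\,h(T_1)\,X=h(T).
\]
It consists of at most $s(k+1)$ factors $h(i,i')$, whose intervals partition $[T_1,T]$, and at most $2sk$ further factors $z\in H$, each with $\norm z\leq C2^{-Q/s}T_0$.
\end{lemma}

\begin{proof}
Put $E_1=E$ and $C_1=3+(2k+2)s$. We construct $X_2,\dots,X_s$ so that
\[
    E_j:=E_{j-1}\,h(T_{j-1})\,X_j\,h(T_j)^{-1}
\]
lies in $H_{j+1}$ and satisfies $\norm{E_j}\leq\norm{E_{j-1}}+(2k+2)T_j$. The latter gives $\norm{E_j}\leq C_1T_j$ for every $j$. At the end $E_s=1$, and $X=X_2\cdots X_s$ has the required property.

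Suppose that $E_{j-1}\in H_j$ has been constructed. Its component $\eta$ of degree $j$ lies in $\ff_j(U)$, and $|\eta|\leq(C_1T_{j-1})^j$. Let $f_1,\dots,f_p$ be an orthonormal basis of $U$. The linear map
\[
    (Z_1,\dots,Z_p)\mapsto\sum_l[Z_l,f_l]
\]
from $\ff_{j-1}(U)^p$ to $\ff_j(U)$ is onto. Up to an isometry it depends only on $p$ and $j$, so it has a right inverse of norm at most $C$. Expanding the $f_l$ by Lemma \ref{lem:span}, we obtain $Y_1,\dots,Y_p\in\ff_{j-1}(U)$ with $\sum_l[Y_l,q_l]=-\eta$. By \eqref{eq:good} they satisfy
\[
    |Y_l|\leq\frac{C\,T_{j-1}^j}{\omega_p(T_j)}\leq C\,T_0^{j-1}\left(\frac{T_{j-1}}{T_0}\right)^{j-Q}\leq C\,2^{-Q}\,T_0^{j-1}.
\]
Therefore $z_l=\exp Y_l$ has $\norm{z_l}\leq C|Y_l|^{1/(j-1)}\leq C2^{-Q/s}T_0$, which is at most $T_0$ when $Q$ is large. With the times from Lemma \ref{lem:span}, define
\[
    X_j=\left(z_1h(i_0,i_1)z_1^{-1}\right)\cdots\left(z_ph(i_{p-1},i_p)z_p^{-1}\right)h(i_p,T_j).
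\]
The bound on $\norm{E_j}$ follows from subadditivity. Modulo $H_{j+1}$, the Baker--Campbell--Hausdorff formula gives
\[
    z_l\,h(i_{l-1},i_l)\,z_l^{-1}\equiv\exp([Y_l,q_l])\,h(i_{l-1},i_l),
\]
and $\exp([Y_l,q_l])$ is central. Hence $X_j\equiv\exp(-\eta)\,h(T_{j-1},T_j)$, and so $E_j\equiv E_{j-1}\exp(-\eta)\equiv1$.
\end{proof}

\subsection{Deleting pieces of the geodesic}
Let $v=\pi w(T_1)/T_1$ be the vector of letter frequencies up to time $T_1$. By rounding the coordinates of $Lv$, we find a word of length $L$ whose product $\tilde b\in F_\Z$ satisfies $|\pi\tilde b-Lv|\leq\sqrt k$. We put $b=\Pi\tilde b\in\Lambda(L)$. This element does not depend on $m$.

\begin{lemma}[Deletion]\label{lem:deletion}
Suppose that $2^Q\geq L^2$, and let $m$ be an integer such that $t=Lm$ lies in $[T_0,T_1]$. There are $L$ non-overlapping intervals $[i,i+m]\subset[0,T_1]$ such that, if $\Delta$ is the sum of the vectors $\pi w(i,i+m)$ and $y=\exp(P_U\Delta)$, then
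\[
    \norm{\tilde b^{-m}y}\leq C\,L^{-1/(2s)}\,t.
\]
\end{lemma}

\begin{proof}
Let $m'=\lfloor T_1/m\rfloor\geq L$. Choose $L$ of the $m'$ intervals $[jm,(j+1)m]$, $0\leq j<m'$, uniformly without replacement. Every increment has norm at most $m$, so the total variance of $\Delta$ is at most $Lm^2$. Its mean is $t\,\pi w(mm')/(mm')$, which differs from $tv$ by at most $2tm/T_1\leq2t/L$. Some choice therefore has $|\Delta-tv|\leq3t/\sqrt L$.

Each increment is within $2\delta$ of $U$, so \eqref{eq:margins} gives $|P_U\Delta-\Delta|\leq2L\delta\leq2t/L$. Thus
\[
    |P_U\Delta-tv|\leq5t/\sqrt L.
\]
Since $\norm{\tilde b}\leq L$, the component of degree $j$ of $\log\tilde b$ has norm at most $CL^j$. Also $m\geq2^Q/L\geq L$. Consequently
\[
    |m\log\tilde b-tv|_t\leq\frac{\sqrt k}{L}+C\sum_{j=2}^sm^{1-j}\leq\frac CL.
\]
The exponential map is Lipschitz on bounded sets in any submultiplicative norm, so $|\tilde b^m-y|_t\leq C/\sqrt L$. Both elements have $\norm\cdot\leq t$, and Lemma \ref{lem:stability} applies.
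\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
Fix $m$ with $t=Lm\in[T_0,T_1]$, and take the intervals and the element $y$ from Lemma \ref{lem:deletion}. Removing these intervals from $[0,T_1]$ leaves at most $L+1$ intervals $[i,i']$, of total length $T_1-t$. Let $D$ be the product, in order, of the corresponding elements $h(i,i')$.

By construction $\pi(yD)=\pi h(T_1)$. Hence $E=yD\,h(T_1)^{-1}$ lies in $H_2$, and $\norm E\leq3T_1$. Lemma \ref{lem:correction} provides a product $X$ with
\begin{equation}\label{eq:identity}
    h(T)^{-1}\,y\,D\,X=1.
\end{equation}

We now return to the lattice. In \eqref{eq:identity}, replace each $h(i,i')$ by $w(i,i')$, replace $h(T)^{-1}$ by $w(T)^{-1}$, replace $y$ by $\hat y$, and replace each small factor $z$ by $\hat z$. Write $W\in F_\Z$ for the element that $DX$ becomes. There are at most $L+C$ factors, all with $\norm\cdot\leq CT$. By Lemma \ref{lem:flat} and \eqref{eq:rounding}, each changes by at most $C\delta/T$ in the norm $|\cdot|_T$. Lemma \ref{lem:stability} and \eqref{eq:good} now give
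\begin{equation}\label{eq:residual}
    \norm{w(T)^{-1}\hat yW}\leq C_L\left(\frac\delta T\right)^{1/s}T\leq C_L\,T_0\left(\frac{T_0}{T}\right)^{(Q+1)/s-1}\leq C_L\,2^{-Q/s}\,t.
\end{equation}

Since $g\,\Pi w(\ell)\in A$, we have $u(gb^m)\leq\varrho(1,\Pi(\tilde b^{-m}w(\ell)))$. We factorise
\[
    \tilde b^{-m}w(\ell)=\left(\tilde b^{-m}\hat y\right)\cdot W\cdot\left(w(T)^{-1}\hat yW\right)^{-1}\cdot w(T,\ell)
\]
and bound the $\varrho$-length of the image of each factor.
\begin{itemize}
\item The first contributes at most $CL^{-1/(2s)}t+C$, by Lemma \ref{lem:deletion}, (F2) and (F3).
\item The element $W$ consists of at most $L+C$ subwords of $w$, of total length $T-t$, and at most $C$ small factors. By \eqref{eq:geodesic} and (F3) it contributes at most $T-t+C2^{-Q/s}t+C_L$.
\item The third contributes at most $C_L2^{-Q/s}t+C$, by \eqref{eq:residual} and (F3).
\item The last contributes at most $\ell-T+\kappa$.
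\end{itemize}
Adding these, and using $\ell\leq u(g)+\kappa$ and $t\geq2^Q$, we get
\[
    u(gb^m)\leq u(g)-t+\left(C\,L^{-1/(2s)}+C_L\,2^{-Q/s}\right)t.
\]
Choose $L$ so that the first term in brackets is at most $1/4$. Then choose $Q$ so large that the second is at most $1/4$ and that Lemmas \ref{lem:correction} and \ref{lem:deletion} apply.
\end{proof}

\section{Volume of level sets}\label{sec:counting}
From now on $L$ and $Q$ are the constants of Proposition \ref{prop:descent}. We first turn a common direction of descent into a covering estimate, and then multiply these estimates over the scales.

\subsection{Disjoint tubes}
\begin{lemma}\label{lem:tubes}
Let $1\leq a\leq R$ be integers, let $b\in\Lambda(L)$, and let $\EE\subset\Gamma$ be a set on which $u$ varies by at most $a$. Suppose that \eqref{eq:descent} holds for all $g\in\EE$ and all integers $m$ with $a\leq Lm\leq R$. Then for every $\gamma\in\Gamma$, the set $\EE\cap\gamma\Lambda(R)$ is covered by at most
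\[
    C\,\frac aR\,\frac{\#\Lambda(R)}{\#\Lambda(a)}
\]
translates of $\Lambda(a)$.
\end{lemma}

\begin{proof}
Let $\EE'$ be a maximal subset of $\EE\cap\gamma\Lambda(R)$ for which the sets $g\Lambda(a)$, $g\in\EE'$, are disjoint. The sets $g\Lambda(2a)$ cover $\EE\cap\gamma\Lambda(R)$, so by (F4) it suffices to bound $\#\EE'$.

We claim that, for a large enough integer $M=M(k,s,\kappa)$, the sets
\begin{equation}\label{eq:tubes}
    g\,\Lambda(a)\,b^{jMa},\qquad g\in\EE',\quad 0\leq j\leq\frac{R}{LMa},
\end{equation}
are pairwise disjoint. This is clear for two sets with the same $j$. If two sets with different $j$ meet, then $g'z'=gzb^m$ for some $g,g'\in\EE'$, some $z,z'\in\Lambda(a)$, and some $m\geq Ma$ with $Lm\leq R$.

Lift $b$ and $z$ to $\tilde b,\tilde z\in F_\Z$ with $\norm{\tilde b}\leq L$ and $\norm{\tilde z}\leq a$. Then $|\tilde z-1|_{Lm}\leq C/M$. Comparing $\tilde b^{-m}\tilde z\tilde b^m$ with $\tilde b^{-m}\cdot1\cdot\tilde b^m$ by Lemma \ref{lem:stability}, and using (F3), we find
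\[
    \varrho(1,b^{-m}zb^m)\leq CM^{-1/s}Lm.
\]
Since $g'z'=gb^m\cdot b^{-m}zb^m$, it follows that
\[
    u(g')\leq u(gb^m)+CM^{-1/s}Lm+\kappa a\leq u(g)-\left(\frac12-CM^{-1/s}-\frac\kappa M\right)Lm.
\]
For $M$ large the right side is less than $u(g)-a$. This contradicts the hypothesis on $\EE$ and proves the claim.

There are at least $\#\EE'\cdot R/(LMa)$ sets in \eqref{eq:tubes}. Each has $\#\Lambda(a)$ elements and lies in $\gamma\Lambda(3R)$. Finally, $\#\Lambda(3R)\leq C\#\Lambda(R)$ by (F4).
\end{proof}

\subsection{Level sets in nilpotent groups}
\begin{proof}[Proof of Theorem \ref{thm:group}]
We may assume that $R>64\kappa a$, as otherwise the bound is trivial. Put
\[
    \underline x=\lceil\log_2a\rceil,\qquad\overline x=\lfloor\log_2(R/8)\rfloor,\qquad N=\overline x-\underline x,
\]
so that $1\leq N\leq\log_2(R/a)$. Let $g\in\gamma\Lambda(R)$ satisfy $n\leq u(g)\leq n+a$. The word $w_g$ has length at least $n-\kappa\geq R/8$. Proposition \ref{prop:scales} therefore cuts $[\underline x,\overline x]$ into at most
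\[
    N_*=\left\lceil(C\log(N+1))^{k(s-1)+1}\right\rceil
\]
intervals, each $Q$-good for $w_g$ or of length one. Label each good interval with the element $b\in\Lambda(L)$ given by Proposition \ref{prop:descent}, and leave the others blank. We call this labelled subdivision the \textbf{profile} of $g$. A profile is determined by a list of at most $N_*$ right endpoints and labels, so there are at most $(CN)^{N_*}$ profiles.

Let $\EE$ be the set of all such $g$ with one fixed profile, and let $[x,x']$ be an interval of that profile. The intersection of $\EE$ with any translate of $\Lambda(2^{x'})$ is covered by at most
\begin{equation}\label{eq:step}
    C\,\frac{2^x}{2^{x'}}\,\frac{\#\Lambda(2^{x'})}{\#\Lambda(2^x)}
\end{equation}
translates of $\Lambda(2^x)$. For an interval of length one this follows from (F4). For a labelled interval it is Lemma \ref{lem:tubes}, which applies because $u$ varies by at most $a\leq2^x$ on $\EE$.

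Cover $\gamma\Lambda(R)$ by $C$ translates of $\Lambda(2^{\overline x})$, and apply \eqref{eq:step} to the intervals of the profile from the top down. The ratios telescope, and each of the final translates has $\#\Lambda(2^{\underline x})$ elements. Hence
\[
    \#\EE\leq C^{N_*+1}\,2^{\underline x-\overline x}\,\#\Lambda(2^{\overline x})\leq C^{N_*+2}\,\frac aR\,\#\Lambda(R).
\]
Summing over the profiles, the total factor in front of $(a/R)\#\Lambda(R)$ is at most
\[
    \exp\left(CN_*\log(N+1)\right)\leq\exp\left(C\left(\log\log(16R/a)\right)^{k(s-1)+2}\right).\qedhere
\]
\end{proof}

\subsection{Level sets in transitive graphs}
For the rest of the paper, constants may depend on $G$.

\begin{proof}[Proof of Theorem \ref{thm:level}]
Take $\Gamma$, $\varrho$, $\kappa$ and $\varphi$ from Lemma \ref{lem:reduction}. If $R<4\kappa a$, the claim follows from \eqref{eq:growth}. Otherwise put $n'=n-\kappa$ and $a'=a+2\kappa$. Then $a'\leq3\kappa a\leq R$. Also $n\geq R/2\geq2\kappa$, so $R\leq4n'$.

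The map $\varphi$ has fibres of bounded size, and it sends the set to be counted into
\[
    \{g\in\varphi(y)\Lambda(R):n'\leq\varrho(g,\varphi(A))\leq n'+a'\}.
\]
Apply Theorem \ref{thm:group} and the bound $\#\Lambda(R)\leq CR^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Take $A=\{o\}$, $y=o$, $a=1$ and $R=n=r$ in Theorem \ref{thm:level}. The limit then follows from Lemma \ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:annular}]
Let $A'$ be a maximal subset of $A$ whose points are at mutual distance greater than $2n$. The balls $B(x,n)$, $x\in A'$, are disjoint, so $\#B(A,n)\geq cn^d\#A'$. The balls $B(x,4n)$, $x\in A'$, cover $B(A,n+a)$. By \eqref{eq:growth}, each of them is covered by $C$ balls of radius $n$. Applying Theorem \ref{thm:level} in each of these gives
\[
    \#B(A,n+a)-\#B(A,n)\leq C\,\#A'\,a\,n^{d-1}\,\Psi(n/a),
\]
and the result follows.
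\end{proof}

\section{Applications to long-range percolation}\label{sec:percolation}
We finish with the proofs of Corollaries \ref{cor:isolation} and \ref{cor:cluster}. Constants may now depend on $J$, and in the second proof on $\beta$.

\begin{proof}[Proof of Corollary \ref{cor:isolation}]
Put $\tau=d(\alpha-1)>0$. Summing \eqref{eq:kernel} over dyadic annuli, as in \cite[Section 2.3]{MK26a}, gives $\sum_{y\notin B(x,z)}J(x,y)\leq C(z+1)^{-\tau}$ for all $z\geq0$. Hence
\[
    J(B(r),B(r)^c)\leq C\sum_{x\in B(r)}\left(1+r-d_G(o,x)\right)^{-\tau}.
\]
The vertices with $r-d_G(o,x)\geq\lfloor r/4\rfloor$ contribute at most $Cr^{d-\tau}$. For $1\leq a\leq r/2$, Theorem \ref{thm:level} with $n=r-a$ and $R=r$ shows that at most $ar^{d-1}\Psi(r/a)$ vertices of $B(r)$ have $r-d_G(o,x)\leq a$. Letting $a$ run over the powers of two in $[1,r/2]$, we obtain
\[
    J(B(r),B(r)^c)\leq Cr^{d-\tau}\Big(1+\sum_a(a/r)^{1-\tau}\,\Psi(r/a)\Big).
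\]
If $\tau<1$, the sum is bounded because $\Psi(t)=t^{o(1)}$, and $d-\tau=d(2-\alpha)$. If $\tau\geq1$, each of the $O(\log r)$ terms contributes at most $Cr^{d-1}\Psi(r)$. This proves the upper bounds.

For the lower bounds, choose $M$ with $\#B(Mr)\geq2\#B(2r)$ for all $r$. The pairs $x\in B(r)$, $y\in B(Mr)\setminus B(2r)$ have total weight at least $cr^{d(2-\alpha)}$. Moreover, every $y\in S(r+1)$ is at distance $\lceil R_J\rceil$ from some vertex of $B(r)$. By Lemma \ref{lem:lower}, these pairs have total weight at least $cr^{d-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cluster}]
Let $\theta=\P_\beta(\#K=\infty)>0$. Let $r\geq2R_J$ be the least integer for which $B=B(r)$ satisfies $\theta\#B/2\geq n$, so that $r\leq Cn^{1/d}$. Put $\mu=\beta J(B,B^c)$ and $m=\lceil4\mu/\theta\rceil$.

The number of vertices of $B$ in infinite clusters has mean $\theta\#B$, so it is at least $n$ with probability at least $\theta/2$. By Markov's inequality, more than $m$ open edges leave $B$ with probability at most $\theta/4$. A vertex of $B$ in an infinite cluster is connected inside $B$ to an endpoint of one of these edges. So, with probability at least $\theta/4$, there are $m$ vertices whose clusters inside $B$ together contain at least $n$ vertices. By a union bound, some fixed $x_1,\dots,x_m\in B$ have this property with probability at least $(\theta/4)(\#B)^{-m}$.

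Each $x_i$ can be joined to $o$ inside $B$ by at most two edges with lengths in $[R_J,2r]$: directly if $d_G(o,x_i)\geq R_J$, and through a vertex of $S(r)$ otherwise. Each such edge is open with probability at least $cr^{-d\alpha}$. By the Harris inequality, the cluster of $o$ inside $B$ has at least $n$ vertices with probability at least
\[
    (\theta/4)(\#B)^{-m}(cr^{-d\alpha})^{2m}.
\]
Independently of this event, all edges leaving $B$ are closed with probability $e^{-\mu}$. Therefore
\[
    \P_\beta(n\leq\#K<\infty)\geq\exp\left(-C(1+\mu)\log r\right),
\]
and Corollary \ref{cor:isolation} gives $\mu\leq n^\zeta\Psi(n)$.
\end{proof}

\end{document}
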